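\documentclass[11pt,a4paper]{amsart}
\usepackage[T1]{fontenc}
\usepackage[margin=0.9in]{geometry}
\usepackage{lmodern,amsmath,amssymb,amsthm}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\newcommand{\m}{\mathfrak m}
\newcommand{\CC}{\mathbb C}
\newcommand{\PP}{\mathbb P}
\newcommand{\Qb}{\overline{\mathbb Q}}
\newcommand{\OO}{\mathcal O}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cD}{\mathcal D}
\newcommand{\cF}{\mathcal F}
\newcommand{\cG}{\mathcal G}
\newcommand{\cN}{\mathcal N}
\newcommand{\cU}{\mathcal U}
\newcommand{\cV}{\mathcal V}
\newcommand{\sEnd}{\mathcal{E}\!nd}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\rk}{rank}
\DeclareMathOperator{\val}{val}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
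\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}

\title[Small Cohen--Macaulay Modules and Finite Quotients of Groups]
{Small Cohen--Macaulay Modules over Isolated Threefold Singularities and Finite Quotients of Groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
To a finitely presented group $Q$ and an element $w\in Q$ we attach a three-dimensional complete normal quasi-Gorenstein domain over $\CC$ with an isolated singularity. It has a maximal Cohen--Macaulay module if and only if $w$ survives in some finite quotient of $Q$. The modules come from finite \'etale covers of the punctured spectrum, and conversely every maximal Cohen--Macaulay module yields a linear representation of $Q$ that detects $w$. It follows that no algorithm decides the existence of such a module even for normal isolated threefold singularities, and that the least rank has no computable bound. The equivalence also holds for suitable four-dimensional normal domains of mixed characteristic.
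\end{abstract}

\maketitle

\section{Introduction}

Hochster's small Cohen--Macaulay conjecture \cite{Hochster} predicted that a complete local domain always has a nonzero finitely generated module whose depth is the dimension of the ring. It reduces to normal domains, and dimension three is the first nontrivial case.

In characteristic zero the conjecture is now known to fail. Let $Y$ be a smooth complex projective surface with signature $\sigma(Y)=K_Y^2-8\chi(\OO_Y)$, and let $H$ be ample and globally generated. Anghel \cite{Anghel} showed that the section ring has no graded maximal Cohen--Macaulay module when $\sigma(Y)>H^2$. For the completed section ring, nonexistence was proposed by Chen \cite{Chen} when moreover $K_Y\equiv4H$, and was proved in \cite{OpenAI} when $\sigma(Y)>2H^2$ and by Anghel and Chindea \cite{AC} whenever $\sigma(Y)>H^2$. See \cite{Survey} for a survey.

In the other direction, Xie \cite{Xie} extended a theorem of Tavanfar and Shimomoto on quasi-Gorenstein threefold singularities. His result is that a complete local ring of dimension $d$ and depth $d-1$ has a maximal Cohen--Macaulay module if its deficiency module $K^{d-1}$ is cyclic. The same paper points to the broader problem of finding the structural conditions that govern existence and nonexistence.

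These criteria, positive and negative, can all be checked by a finite computation. We show that no criterion of that kind can be both necessary and sufficient. This is so already for normal quasi-Gorenstein threefold singularities that are isolated. For them the existence problem contains the problem of describing the finite quotients of an arbitrary finitely presented group.

Say that a ring is \emph{given by equations} if it is presented as $\CC[[y_1,\dots,y_N]]/(f_1,\dots,f_c)$ with $f_i\in\Qb[y_1,\dots,y_N]$. Our main result is the following.

\begin{theorem}\label{main}
There is an algorithm which, from a finite presentation of a group $Q$ and a word $w$ in its generators, produces a ring $A$ given by equations with the following properties.
\begin{enumerate}
\item $A$ is a normal quasi-Gorenstein domain of dimension $3$ with an isolated singularity.
\item $A$ has a maximal Cohen--Macaulay module if and only if $w$ has nontrivial image in some finite quotient of $Q$.
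\end{enumerate}
\end{theorem}

By a theorem of Slobodskoi, the group-theoretic condition in (2) is undecidable. This has the following consequences.

\begin{corollary}\label{cor}
For three-dimensional normal quasi-Gorenstein isolated singularities given by equations, no algorithm decides whether a maximal Cohen--Macaulay module exists. When one exists, its least possible rank is not bounded by any computable function of the equations.
\end{corollary}

Proposition~\ref{mixed} gives the analogue of Theorem~\ref{main}(2) in mixed characteristic and dimension four. The method does not apply in equal characteristic $p$.

The construction starts on the boundary $\sigma(Y)=H^2$ of the signature obstruction. There every maximal Cohen--Macaulay module over the completed section ring comes from a bundle $V$ on $Y$ with $\sEnd\,V$ numerically flat. We pass to a tower of double covers of this ring. Each cover but the last forces an involution of $V$, and together these involutions represent a product $\Gamma$ of two virtually free groups. The last cover forces a nonzero endomorphism of $V$ on which prescribed elements of $\Gamma$ act by prescribed signs. This is where $Q$ and $w$ enter.

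Several ingredients have earlier sources. Bogomolov's inequality was brought to this problem by Anghel. Elementary transformations along the exceptional surface are used as in \cite{Chen,OpenAI}, following \cite{ChenSun}. Kapovich and Koll\'ar \cite{KK} showed that every finitely presented group is the fundamental group of the link of an isolated threefold singularity. The gluing of sheets below is modelled on Davis's reflection construction \cite{Davis}. The group theory uses Mihailova's fibre product \cite{Mihailova}, and a central involution in the manner of Slofstra \cite{Slofstra}.

Section~\ref{construction} proves the results above from two propositions on section rings. Section~\ref{sectionrings} proves those propositions. Its basic example is one of Hirzebruch's ball quotients \cite{Hirzebruch}.

\subsection*{Notation}
Varieties are defined over $\Qb\subset\CC$. Maximal Cohen--Macaulay modules are nonzero and finitely generated. We use additive and multiplicative notation for line bundles, and omit pullbacks when no confusion can arise. A sheaf is \emph{acyclic} if all its cohomology groups vanish.

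For an ample line bundle $H$ on a smooth connected projective surface $Y$, let $G(Y,H)$ be the local ring of $\bigoplus_{j\ge0}H^0(Y,H^j)$ at the vertex. Let $X(Y,H)$ be the base change of $\Spec_Y\bigoplus_{j\ge0}H^j$ to this ring. It is regular and proper over $G(Y,H)$. The zero section $Y$ is cut out by the tautological section of $H^{-1}$, and its complement is the punctured spectrum. A hat denotes base change to the ring obtained by extending scalars to $\CC$ and completing.

We call $(Y,H)$ \emph{extremal} if $H$ is ample and globally generated and there is a line bundle $\cU$ such that
\[
2\,\cU\equiv K_Y+3H,\qquad \cU-H\ \text{ and }\ \cU-2H\ \text{ are acyclic}.
\]
Riemann--Roch for $\cU-H$ then gives $\sigma(Y)=H^2$. We fix three sections $x=(x_0,x_1,x_2)$ of $H$ without common zero. They define a finite flat map $f\colon Y\to\PP^2$, and a finite flat map from $\widehat X(Y,H)$ to the blow-up $\mathrm{Bl}$ of the closed point of $\Spec\CC[[x]]$. The bundle $f_*\cU$ is trivial, since its twists by $-1$ and $-2$ are acyclic \cite[Prop.~2.1]{ESW}.

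A vector bundle on $Y_\CC$ is \emph{numerically flat} if it is an iterated extension of unitary flat bundles. A nonzero section of such a bundle vanishes nowhere. Its restriction to a smooth connected curve, twisted by a line bundle of negative degree, has no nonzero section. Both facts follow by induction from the unitary case.

\section{The Double Cover Construction}\label{construction}

We use the following two propositions, which are proved in Section~\ref{sectionrings}.

\begin{proposition}\label{rigid}
Let $(Y,H)$ be extremal, and let $M$ be a maximal Cohen--Macaulay $\widehat G(Y,H)$-module. The sheaf defined by $M$ on the punctured spectrum extends to a vector bundle $\cV$ on $\widehat X(Y,H)$ such that $\sEnd(\cV|_Y)$ is numerically flat.
\end{proposition}

\begin{proposition}\label{supply}
There is an even integer $\kappa>0$ with the following property. Take a nonempty finite set $Z\subset\PP^1\times\PP^1$, and $\ell$ distinct smooth curves of bidegree $(1,1)$, no three of which pass through a point of $Z$. Let $n>\ell+(\kappa+1)|Z|$. Then there are a surface $P$, obtained by blowing up $Z$ and finitely many further points off the curves, an ample line bundle $\Lambda$ on $P$, an extremal pair $(Y,H)$, and a finite surjection $Y\to P$, such that the following hold.
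\begin{enumerate}
\item $\Lambda$ pulls back to $\kappa H$. Near the strict transforms of the curves, $\Lambda\cong\OO(2\kappa n,2\kappa n)-\kappa E_Z$, where $E_Z$ is the exceptional divisor over $Z$.
\item $H^1(P,\Lambda-C)=0$ for every reduced sum $C$ of these strict transforms.
\item The preimage $C_Y\subset Y$ of each strict transform $C$ is smooth and connected, and the map $H^0(Y,\cA)\to H^0(C_Y,\cA)$ is bijective for every numerically flat bundle $\cA$.
\end{enumerate}
\end{proposition}

\subsection{The group and the graph}
Let $\Pi$ be the free product of $r$ groups of order two. Its commutator subgroup $\Phi$ has index $2^r$ and is free of rank $1+2^{r-1}(r-2)$. Set $\Gamma=\Pi\times\Pi$. We index the standard involutions $\sigma_D$ of $\Gamma$ by a set $\cD=\cD_1\sqcup\cD_2$, with one part for each factor. Thus $\Gamma^{\rm ab}=\{\pm1\}^{\cD}$.

\begin{lemma}\label{group}
From $Q$ and $w$ one can compute $r$, finitely many elements $\gamma_i\in\Phi\times\Phi$, and signs $\varepsilon_i$, with the following properties.
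\begin{enumerate}
\item Suppose that a complex representation of $\Gamma$ of finite dimension $d$ contains a vector $T\ne0$ with $\gamma_iT=\varepsilon_iT$ for all $i$. Then $w$ acts nontrivially in a representation of $Q$ of dimension at most $d$, and $w$ survives in a finite quotient of $Q$.
\item Suppose that $w$ survives in a finite quotient of $Q$. Then $\Gamma\to\Gamma^{\rm ab}$ factors through a finite quotient $\Omega$ of $\Gamma$ such that, whenever a product of the $\gamma_i^{\pm1}$ is trivial in $\Omega$, the corresponding product of signs is $1$.
\end{enumerate}
\end{lemma}

\begin{proof}
Set
\[
Q^+=\langle Q,b,c,J\mid J^2=1,\ J\text{ central},\ [b,c]=1,\ [wbw^{-1},c]=J\rangle .
\]
Take $r$ large and write $Q^+$ as the quotient of $\Phi$ by finitely many relators $\rho$. Let $j\in\Phi$ represent $J$. The $\gamma_i$ with sign $+1$ are the pairs $(y,y)$, for $y$ in a basis of $\Phi$, and the pairs $(\rho,1)$. There is one more, namely $(j,1)$, with sign $-1$.

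(1) The diagonal of $\Phi\times\Phi$ fixes $T$. Hence for every $y\in\Phi$, the element $(y^{-1}\rho y,1)$ fixes $T$ and $(y^{-1}jy,1)$ negates it. The span of the vectors $(y,1)T$ is therefore a nonzero representation of $Q^+$ in which $J=-1$. If $w$ acted trivially, $J$ would act as $[b,c]=1$. So $w$ acts nontrivially. Finitely generated linear groups are residually finite by Malcev's theorem, which gives the last assertion.

(2) Let $w$ survive in the finite quotient $\bar Q$. Let $Q$ permute the factors of $(\CC^2)^{\otimes\bar Q}$ by left translation. Let $b$ act by $\left(\begin{smallmatrix}0&1\\1&0\end{smallmatrix}\right)$ in the factor indexed by $1$, and $c$ by $\left(\begin{smallmatrix}1&0\\0&-1\end{smallmatrix}\right)$ in the factor indexed by $w$. This defines a representation $\tau$ of $Q^+$ by signed permutation matrices with $\tau(J)=-1$. Choose a normal subgroup $\Pi_0\subset\Pi$ of finite index contained in $\ker(\tau|_\Phi)$, and put $\Omega=(\Pi/\Pi_0)^2$. If a product of the $\gamma_i^{\pm1}$ equals $(y,y')$ and has sign $\epsilon$, then $\tau(y)=\epsilon\,\tau(y')$. So $\epsilon=1$ when $y,y'\in\Pi_0$.
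\end{proof}

Write each $\gamma_i$ as a word of length at least three in the $\sigma_D$. Let $\Theta$ be the graph formed by one cycle for each word, all joined at a base vertex $v_0$. Each edge $e$ carries a letter $D_e\in\cD$. Each vertex $v$ carries the image $\alpha(v)\in\{\pm1\}^{\cD}$ of the corresponding initial subword. The values of $\alpha$ at the two ends of $e$ differ exactly in the coordinate $D_e$. Let $\varepsilon\in H^1(\Theta,\{\pm1\})$ take the value $\varepsilon_i$ on the $i$-th cycle. The index $j$ on curves and divisors below runs over both vertices and edges of $\Theta$.

\subsection{A configuration of curves}
In $\PP^1\times\PP^1$ choose general curves of bidegree $(1,1)$: a curve $D$ for each element of $\cD$, and a curve $C_v$ for each vertex. For each edge $e=vv'$ choose a point $p_e\in C_v\cap C_{v'}$ and a general $(1,1)$-curve $C_e$ through it. Let $\ell$ be the total number of curves. They meet pairwise transversally, and the $p_e$ are the only triple points. We keep the following intersection points:
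\[
p_e,\qquad\text{one point of each }C_e\cap D_e,\qquad\text{one point of each }D\cap D'\ \ (D\in\cD_1,\ D'\in\cD_2).
\]
The set $Z$ will consist of all other intersection points, together with some \emph{free} points, each lying on exactly one curve.

Fix $m>8\kappa(\kappa+1)\ell$ prime to $\kappa$, and put $q=m+\kappa$. The integers $q$, $q+\kappa$ and $4\kappa$ are pairwise coprime. So there are arbitrarily large $n$ for which
\[
N_D=\frac{4\kappa n+2m}{q},\qquad N_v=N_D+\val(v),\qquad N_e=\frac{4\kappa n+m+2q}{q+\kappa}
\]
are integers, where $\val(v)$ is the valency. Add free points until $Z$ has $N_D$, $N_v$ and $N_e$ points on $D$, $C_v$ and $C_e$ respectively. Then $|Z|\le4\kappa\ell n/m+O(1)$, so Proposition~\ref{supply} applies for large $n$. From now on $D$ and $C_j$ denote the strict transforms in $P$. A curve through $N$ points of $Z$ has self-intersection $2-N$ and $\Lambda$-degree $\kappa(4n-N)$. Hence
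\begin{equation}\label{degrees}
(mD+\Lambda)\cdot D=0,\qquad (mC_v+\Lambda)\cdot C_v+q\val(v)=0,\qquad (qC_e+\Lambda)\cdot C_e+m=0 .
\end{equation}

Let $s_D$ be the section of $\OO_P(D)$ defining $D$. Let $P'\to P$ be the finite flat cover
\[
z_D^2=s_D^{2m}\qquad(D\in\cD),
\]
where $z_D$ takes values in $\OO(mD)$. It is the union of the sheets $P_\alpha=\{z_D=\alpha_Ds_D^m\}\cong P$, for $\alpha\in\{\pm1\}^{\cD}$. Let $W_v$ be the copy of $C_v$ in $P_{\alpha(v)}$. For $e=vv'$, let $W_e$ be the union of the copies of $C_e$ in $P_{\alpha(v)}$ and $P_{\alpha(v')}$; these two copies have contact of order $m$ over $C_e\cap D_e$.

Each $W_j$ is a connected component of the preimage of $C_j$, and is a reduced Cartier divisor. The only intersections among the $W_j$ are one node $W_v\cap W_e$, over $p_e$, for each end $v$ of each edge $e$. Set
\[
W=\sum_jW_j,\qquad \cN=\OO_{P'}\Bigl(m\sum_vW_v+q\sum_eW_e\Bigr)\otimes\Lambda .
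\]
By \eqref{degrees}, $\cN$ is trivial on $W_v\cong\PP^1$. It is also trivial on $W_e$, where it is the pullback of the degree zero bundle $(qC_e+\Lambda)|_{C_e}+mp_e$. Thus $\cN|_W$ is given by gluing constants at the nodes, that is, by a class in $H^1(\Theta,\Qb^{\times})$.

\begin{lemma}\label{tuning}
The free points can be chosen so that this class is $\varepsilon$.
\end{lemma}

\begin{proof}
By Proposition~\ref{supply}(1), the class depends only on $Z$ and $n$. Let $Z_v$ be the divisor of free points on $C_v\cong W_v$. Then $\cN|_W=\cN_0(-q\sum Z_v)$, where neither the curve $W$ nor the bundle $\cN_0$ depends on the $Z_v$. Replacing $Z_v$ by $Z_v+\operatorname{div}(\varphi)$ multiplies the gluing constant at $W_v\cap W_e$ by $\varphi(p_e)^{\pm q}$.

Since $\deg Z_v\ge\val(v)$ for large $n$, the functions $\varphi\in H^0(\OO(Z_v))$ whose values at the $p_e$ are proportional to given nonzero numbers form a linear system without base points. Its general member is reduced and avoids the intersection points of the curves. So the gluing constants at the nodes on $W_v$ can be prescribed up to a common factor, and such a factor does not change the class.
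\end{proof}

\subsection{The ring}
Fix $Z$ as in Lemma~\ref{tuning}, and take $P,\Lambda,Y,H$ from Proposition~\ref{supply}. Put
\[
X_P=X(P,\Lambda),\qquad X=X(Y,H),\qquad G=G(Y,H).
\]
Denote the tautological sections on $X_P$ and $X$ by $u$ and $t$. There is a finite map $X\to X_P$ with $u=t^\kappa$.

Let $C^D$ be the sum of the curves $C_j$ disjoint from $D$. For $i\le m$ the bundle $iD+\Lambda-C^D$ has nonnegative degree on $D\cong\PP^1$, and for $i=m$ it is trivial there. Proposition~\ref{supply}(2) and induction on $i$ give $H^1(P,(m-1)D+\Lambda-C^D)=0$. So there is a section
\[
g_D\in H^0(P,mD+\Lambda)
\]
that vanishes on $C^D$ and has no zero on $D$. Define a finite flat cover $X_1\to X_P$ by
\begin{equation}\label{first}
z_D^2=s_D^{2m}+(g_Du)^2\qquad(D\in\cD).
\end{equation}
The locus $u=0$ in $X_1$ is $P'$.

Over $C_j$, the equations \eqref{first} with $D\cap C_j=\emptyset$ split. Let $S_j\subset X_1$ be the part of the preimage of $C_j$ on which $z_D=\alpha(v)_Ds_D^m$ for all such $D$. Here $v=j$ if $j$ is a vertex, and $v$ is either end of $j$ if $j$ is an edge. Then $S_j$ is a Cartier divisor with $S_j\cap P'=W_j$. Put $S=m\sum S_v+q\sum S_e$, and extend $\cN$ to $X_1$ as $\OO(S)\otimes\Lambda$.

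\begin{lemma}\label{section}
If $n$ is large, then for large odd $l$ the bundle $\cN^{2l}$ has a section $h$ with no zero on $S$.
\end{lemma}

\begin{proof}
The curve $W$ is the complete intersection of $\sum S_j$ and $P'$. Its conormal bundle is therefore $\OO_W(-\sum S_j)\oplus\Lambda|_W$. On every component of $W$ the degrees of both summands tend to infinity with $n$, while the degree of $\omega_W$ does not depend on $n$. So for large $n$ all positive symmetric powers of the conormal bundle have vanishing $H^1$.

By Lemma~\ref{tuning}, $\cN^{2l}$ is trivial on $W$. A trivialization thus lifts to the formal completion of $X_1$ along $W$. Restrict it to $2lS$, a proper $G(P,\Lambda)$-scheme whose closed fibre has support $W$. The theorem on formal functions gives a section of $\cN^{2l}$ on $2lS$ that has no zero on $W$, hence no zero at all. It lifts to $X_1$ for large $l$, because $H^1(X_1,\cN^{2l}(-2lS))=H^1(X_1,\Lambda^{2l})=0$ by Serre vanishing.
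\end{proof}

Let $s$ be the section of $\OO(lS)$ defining $lS$. Define a double cover $X_2\to X_1$ by
\begin{equation}\label{last}
z^2=s^2+hu^{2l}.
\end{equation}
The square roots of $h$ in $\cN^l$ form an \'etale double cover of $lS$. Its restriction to each $W_j$ is trivial. Since $l$ is odd,
\begin{equation}\label{torsor}
\text{its restriction to $W$ has class }\varepsilon\in H^1(\Theta,\{\pm1\}).
\end{equation}

Let $X_i^Y=X_i\times_{X_P}X$. Let $U\subset X$ and $U_i\subset X_i^Y$ be the complements of $t=0$.

\begin{lemma}\label{normal}
If the $g_D$, and afterwards $h$, are taken to be general scalar multiples of sections as above, then $R=H^0(X_2^Y,\OO)$ is a normal local domain, finite over $G$, with regular punctured spectrum $U_2$.
\end{lemma}

\begin{proof}
The pairs $(s_D^m:g_Du)$ and $(s^2:hu^{2l})$ define morphisms from $U$ and $U_1$ to $\PP^1$. So $U_2\to U$ is a tower of double covers, each branched along one or two general fibres of a morphism to $\PP^1$. By generic smoothness, $U_2$ is regular.

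The scheme $X_2^Y$ is finite and flat over $X$, hence Cohen--Macaulay. It is \'etale over the generic point of $Y$, so it is normal. Its closed fibre is a union of copies of $Y$, joined along the preimages of the curves $D$ and of $W$, and is therefore connected. The assertions now follow from Stein factorization.
\end{proof}

Finally we make the ring quasi-Gorenstein. Let $\omega$ be the canonical module of $R$, and let $b_1,\dots,b_k$ generate $\m_R\operatorname{Hom}_R(\omega,R)$. They generate $\omega^{-1}$ on $U_2$. After a general rescaling, $\sum b_i^2$ has regular zero scheme on $U_2$, by Bertini's theorem. Make $R\oplus\omega$ a ring by setting $yy'=\sum b_i(y)b_i(y')$ for $y,y'\in\omega$. This ring is local, satisfies $S_2$, and has regular punctured spectrum, so it is a normal domain. Its canonical module $\operatorname{Hom}_R(R\oplus\omega,\omega)$ is free of rank one. We set
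\[
A=\widehat R\oplus\widehat\omega .
\]
By excellence, $A$ satisfies Theorem~\ref{main}(1).

\begin{lemma}\label{gorenstein}
$A$ has a maximal Cohen--Macaulay module if and only if $\widehat R$ does.
\end{lemma}

\begin{proof}
One direction is restriction of scalars. For the other we use the usual Clifford algebra construction. Let $M$ be maximal Cohen--Macaulay over $\widehat R$, and choose pairwise anticommuting involutions $c_1,\dots,c_k$ of some $\CC^d$. Let $y\in\omega$ act on $M\otimes_\CC\CC^d$ by $\sum b_i(y)\otimes c_i$. Since $\omega$ has rank one, $b_i(y)b_{i'}(y')$ is symmetric in $i$ and $i'$. So this defines an $A$-module structure.
\end{proof}

\subsection{From modules to representations}

\begin{proposition}\label{necessary}
Let $M$ be a maximal Cohen--Macaulay $\widehat R$-module, of rank $N$ over $\widehat G$. Then the hypothesis of Lemma~\ref{group}(1) holds with $d\le N^2$.
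\end{proposition}

\begin{proof}
Take $\cV$ from Proposition~\ref{rigid}, and put $V=\cV|_Y$. Evaluation at any point embeds the algebra $\End(V)$ in the algebra of $N\times N$ matrices. So identities in $\End(V)$ may be checked at a single point. By Proposition~\ref{supply}(3), an endomorphism of $V$ on $D_Y$ or on $(C_j)_Y$ extends uniquely to $Y$, and we identify it with this extension.

\emph{Step 1: the covers \eqref{first}.} The element $z_D$ acts as a nonzero section of $\sEnd(\cV)(mD)$, possibly with a pole along $Y$. The sections $s_D$ and $t$ cut out $D_Y$ transversally in $\widehat X$. Consider the monomials $s_D^at^b$ with $a\ge0$ and $b$ bounded below by minus the order of that pole. Order them by the weight $\kappa a+mb$, and then by $a$. The fractional ideals generated by all monomials from a given one onwards form a filtration. Its successive quotients are the line bundles $(-aD+bH)|_{D_Y}$.

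The leading term of $z_D$ for this filtration is a nonzero section of $\sEnd(V)\otimes((m-a)D+bH)$ on $D_Y$. By \eqref{degrees}, the twisting bundle has degree
\[
\frac{H\cdot D_Y}{m}\,(\kappa a+mb-\kappa m).
\]
This degree must be nonnegative. So $z_D$ lies in the submodule generated by the monomials of weight at least $\kappa m$.

Now let $b$ be the order of $z_D$ along $Y$. We have $b\le0$ by \eqref{first}. By the weight bound, the leading coefficient along $Y$ is divisible by $s_D^m$. The quotient is a nonzero section of $\sEnd(V)(bH)$, which forces $b=0$. Hence $z_D$ has no pole, and $z_D|_Y=s_D^m\iota_D$ with $\iota_D\in\End(V)$.

Since $m$ and $\kappa$ are coprime, the only monomials of weight $\kappa m$ with $a,b\ge0$ are $s_D^m$ and $t^\kappa$. As $g_D$ has no zero on $D$, we get
\[
z_D\equiv s_D^m\,\iota_D+g_Dt^\kappa\,\sigma_D\pmod{\text{higher weights}}
\]
for some $\sigma_D\in\End(V|_{D_Y})=\End(V)$. Squaring and comparing with \eqref{first} gives
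\[
\iota_D^2=\sigma_D^2=1,\qquad \iota_D\sigma_D=-\sigma_D\iota_D .
\]

The fibre of $\widehat X\to Y$ over a closed point $y$ is $\Spec\CC[[t]]$. On it, the leading coefficient of $z_D$ is a nonzero multiple of $\iota_D(y)$ if $y\notin D_Y$, and of $\sigma_D(y)$ if $y\in D_Y$. The $z_D$ commute. Hence the $\iota_D$ commute, and $\sigma_D$ commutes with $\iota_{D'}$ for $D\ne D'$. Moreover $\sigma_D$ commutes with $\sigma_{D'}$ whenever $D$ meets $D'$.

So the $\sigma_D$ define an action of $\Gamma$ on $V$, as the notation suggests. It permutes transitively the joint eigenprojectors $\pi_\alpha$ of the $\iota_D$, which are therefore all nonzero.

\emph{Step 2: the cover \eqref{last}.} The section $h$ has a square root on $W_j$. Since the base ring is complete, this lifts to a square root $\eta_j\in H^0(\widehat S_j,\cN^l)$. On the connected curve $\widehat S_v\cap\widehat S_e$ we have $\eta_e=c_{v,e}\eta_v$ for a sign $c_{v,e}$. By \eqref{torsor}, the cochain sending $e=vv'$ to $c_{v,e}c_{v',e}$ represents $\varepsilon$.

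Let $X^j\subset\widehat X$ be the preimage of $C_j$. For $D$ disjoint from $C_j$, the operators $z_D/s_D^m$ are commuting involutions of $\cV|_{X^j}$. Let $\cV_j$ be the joint eigenbundle corresponding to $S_j$. By \eqref{last},
\[
\theta_j=z/(\eta_ju^l)
\]
acts as an involution of $\cV_j$ away from $t=0$, and it commutes with all the $z_D$. Extend it by zero on the other eigenbundles.

A pole of order $b>0$ along $t=0$ would give a nonzero section of $\sEnd(V)(-bH)$ on $(C_j)_Y$. So $\theta_j$ has no pole, and its restriction to $t=0$ defines $T_j\in\End(V)$. Note that $T_v^2=\pi_{\alpha(v)}\ne0$.

Let $e=vv'$. Restricting to a fibre over $C_e\cap D_e$ shows that $T_e$ commutes with $\sigma_{D_e}$. Restricting to a fibre over $p_e$ shows that
\[
T_v=c_{v,e}\,T_e\pi_{\alpha(v)},\qquad T_{v'}=c_{v',e}\,T_e\pi_{\alpha(v')} .
\]
Conjugation by $\sigma_{D_e}$ exchanges these two projectors. Therefore
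\[
\sigma_{D_e}T_v\,\sigma_{D_e}=c_{v,e}c_{v',e}\,T_{v'} .
\]
Going around the $i$-th cycle of $\Theta$ gives $\gamma_iT_{v_0}\gamma_i^{-1}=\varepsilon_iT_{v_0}$. Thus $T_{v_0}$ is the required vector in the conjugation representation on $\End(V)$.
\end{proof}

\subsection{From finite quotients to modules}

\begin{proposition}\label{sufficient}
If $w$ survives in a finite quotient of $Q$, then $\widehat R$ has a maximal Cohen--Macaulay module.
\end{proposition}

\begin{proof}
Take $\Omega$ from Lemma~\ref{group}(2).

\emph{Step 1: an \'etale cover.} Let $I\subset\cD$ contain at most one element from each of $\cD_1$ and $\cD_2$. Let $P^I\subset P$ be the complement of the curves $D\notin I$. These open sets cover $P$. The subgroup $\Omega_I\subset\Omega$ generated by the $\sigma_D$ with $D\in I$ injects into $\Gamma^{\rm ab}$.

Over $P^I$, the scheme $P'$ is a disjoint union of copies of $\{z_D^2=s_D^{2m},\ D\in I\}$, indexed by $\Gamma^{\rm ab}/\Omega_I$. Take instead one copy for each coset in $\Omega/\Omega_I$, with its sheets labelled by the elements of that coset, compatibly with $\Omega\to\Gamma^{\rm ab}$. Gluing according to the labels gives a finite \'etale cover of $P'$. Its components are copies $P_o$ of $P$, for $o\in\Omega$, with $P_o$ attached to $P_{o\sigma_D}$ along $D$.

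Finite \'etale covers of a proper scheme over a complete local ring are equivalent to those of its closed fibre. So this cover extends to $\widetilde X_1\to\widehat X_1$.

A loop in $\Theta$ lifts to a closed loop in the preimage of $W$ only if its word is trivial in $\Omega$. By Lemma~\ref{group}(2), the class $\varepsilon$ vanishes on that preimage. By \eqref{torsor} and the same equivalence of covers, $h$ has a square root $\eta$ on the preimage of $lS$ in $\widetilde X_1$.

\emph{Step 2: a sheaf on the cover.} The matrix
\[
\begin{pmatrix}s_D^m&g_Du\\ g_Du&-s_D^m\end{pmatrix}
\]
satisfies \eqref{first}. Let $z_D$ act by this matrix on the factor of $\bigotimes_{D\in\cD}\OO_{X_P}^2$ indexed by $D$. This defines a sheaf on $X_1$ that is flat over $X_P$, and whose restriction to $u=0$ is $\bigoplus_\alpha\OO_{P_\alpha}$. Pull it back to $\widetilde X_1\times_{\widehat X_P}\widehat X$, tensor with $\cU$, and call the result $\mathcal E$.

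The direct image of $\mathcal E$ on $\widehat X$ is a vector bundle restricting to $\cU^{\oplus|\Omega|}$ on $Y$. So the direct image of $\mathcal E$ on $\mathrm{Bl}$ is a vector bundle that is trivial on the exceptional plane. Since $H^1(\PP^2,\OO(i))=0$ for all $i$, the theorem on formal functions shows that this bundle is trivial.

\emph{Step 3: the last cover.} Let $\widetilde U_i=\widehat U_i\times_{\widehat X_1}\widetilde X_1$. Consider the ideal
\[
\mathcal I=(s,\ z-\eta u^l)\subset\OO_{\widetilde U_2}=\OO_{\widetilde U_1}\oplus\OO_{\widetilde U_1}(-lS)\,z,
\]
that is, the kernel of the ring homomorphism to $\OO_{\widetilde U_1}/(s)$ sending $z$ to $\eta u^l$. Projection to the second summand gives an exact sequence of $\OO_{\widetilde U_1}$-modules
\[
0\longrightarrow\OO\longrightarrow\mathcal I(lS)\longrightarrow\OO\longrightarrow0 .
\]
So $\mathcal I(lS)\otimes_{\OO_{\widetilde U_1}}\mathcal E$ is an $\OO_{\widetilde U_2}$-module, and over $\widetilde U_1$ it is an extension of $\mathcal E$ by itself.

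Its direct image on the punctured spectrum of $\CC[[x]]$ is an extension of free sheaves. It is free because $H^2_\m(\CC[[x]])=0$. Its global sections form a nonzero $\widehat R$-module that is finite and free over $\CC[[x]]$, as required.
\end{proof}

\subsection{Proofs of the main results}

\begin{proof}[Proof of Theorem~\ref{main}]
We have already checked (1). Part (2) follows from Lemmas~\ref{group} and~\ref{gorenstein} and Propositions~\ref{necessary} and~\ref{sufficient}.

It remains to see that $A$ can be computed. The ring $R\oplus\omega$ is essentially of finite type over $\Qb$, and no completion or finite quotient of $Q$ enters its construction. The integer $\kappa$ and the surface $Y_0$ of Section~\ref{sectionrings} are fixed once and for all. The remaining choices are the integers $m,n,l$, the curves, the set $Z$, the map $\psi$ in the proof of Proposition~\ref{supply}, and the sections $g_D,h,b_i$. Each is specified by finitely many integers and algebraic numbers.

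The conditions imposed on these choices concern degrees, incidence, smoothness, vanishing of sections, and gluing constants. All of them can be tested by Gr\"obner bases. Since suitable choices exist, enumeration finds them. Equations for $A$ are then obtained by computing the direct image of the structure sheaf under a projective morphism, and a canonical module.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor}]
There is a finitely presented group $Q$ for which no algorithm decides whether a given word has trivial image in every finite quotient. This is due to Slobodskoi \cite{Slobodskoi}; see \cite[Thm.~2.1]{BW}. The first assertion follows from Theorem~\ref{main}.

Suppose that the least rank had a computable bound. The ring $A$ has rank $2^{2r+2}$ over $\widehat G$. By Proposition~\ref{necessary} and Lemma~\ref{group}(1), we could then compute an integer $d$ with the following property: $w$ survives in a finite quotient exactly when it acts nontrivially in a complex representation of $Q$ of dimension at most $d$. The latter condition is decidable by elimination theory, a contradiction.
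\end{proof}

\begin{proposition}\label{mixed}
Given $Q$ and $w$, for every sufficiently large prime $p$ there is a four-dimensional complete normal local domain of mixed characteristic $(0,p)$ that has a maximal Cohen--Macaulay module if and only if $w$ survives in a finite quotient of $Q$. One such ring can be computed from $Q$ and $w$.
\end{proposition}

\begin{proof}
Clear denominators in $h$, so that $X_2^Y$ is defined over the unlocalized section ring. All the data, including $\cU$, the sections $x$, and square roots of $h$ on the $W_j$, descend to the ring of integers of a number field with finitely many primes inverted. After inverting finitely many more, we may assume the following.
\begin{itemize}
\item The element $2$ is a unit, and $P$ and $Y$ are smooth with geometrically connected fibres.
\item The maps $Y\to P$ and $f$ are finite, and $f_*\cU$ is trivial.
\item The curves meet exactly as before, and $h$ has no zero on $W$.
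\item The scheme $X_2^Y$ is normal along $t=0$.
\end{itemize}
For the last point, note that the nonnormal locus meets the projective scheme $t=0$ in a closed set with empty generic fibre. These conditions can be tested at any given prime.

Let $\mathfrak o$ be the completion of the base ring at a remaining prime, and put
\[
R_{\mathfrak o}=H^0(X^Y_{2,\mathfrak o},\OO)\otimes_{\mathfrak o[x]}\mathfrak o[[x]] .
\]
As in Lemma~\ref{normal}, this is a complete normal local domain, finite over $\mathfrak o[[x]]$.

If $w$ survives, the proof of Proposition~\ref{sufficient} applies with $\mathfrak o$ in place of $\CC$. Indeed, the cover in Step~1 is constructed by Zariski gluing, so it is \'etale whatever the order of $\Omega$. In Step~3 one uses the complement of $V(x)$ and the vanishing $H^2_{(x)}(\mathfrak o[[x]])=0$. We obtain an $R_{\mathfrak o}$-module that is free over $\mathfrak o[[x]]$.

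Conversely, a maximal Cohen--Macaulay $R_{\mathfrak o}$-module is free over $\mathfrak o[[x]]$. Embed $\mathfrak o$ in $\CC$ over the number field. Tensoring with $\CC[[x]]$ gives a maximal Cohen--Macaulay $\widehat R$-module, and Proposition~\ref{necessary} applies.
\end{proof}

\section{Section Rings of Extremal Surfaces}\label{sectionrings}

\subsection{Modules over an extremal section ring}
The first two steps below also give the inequality $\sigma(Y)\le H^2$ of \cite{AC}. What we need is its case of equality.

\begin{proof}[Proof of Proposition~\ref{rigid}]
A \emph{lattice} will mean a torsion-free coherent extension $\cF$ to $\widehat X$ of the sheaf defined by $M$. Put $\chi(\cF)=\chi(Y,\cF|_Y)$. Given an exact sequence $0\to E'\to\cF|_Y\to E''\to0$, the kernel $\cF'$ of $\cF\to E''$ is again a lattice. It satisfies
\begin{equation}\label{hecke}
0\to E''(H)\to\cF'|_Y\to E'\to0,\qquad \chi(\cF')-\chi(\cF)=\chi(E''(H))-\chi(E'').
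\end{equation}

\emph{Step 1: $\chi(\cF)\ge0$ for every lattice.} The module $M$ is free over $\CC[[x]]$, say of rank $N$. Thus the direct image $\cG$ of $\cF$ on $\mathrm{Bl}$ is a lattice for the trivial bundle, and $\chi(\cG)=\chi(\cF)$.

Let $\mathcal J$ be the ideal of the exceptional plane, and put $\cG_i=\cG\cap\mathcal J^i\OO^N$. Then $\cG_i=\cG$ for $i\ll0$, and $\cG_i=\mathcal J^i\OO^N$ for $i\ge i_0$, say. Write $\cG_i/\cG_{i+1}=K_i(i)$ with $K_i\subset\OO_{\PP^2}^N$. The ranks $r_i$ of the $K_i$ are nondecreasing, and $c_1(K_i)\le0$.

Set $p(i)=(i+1)(i+2)/2$, which is nonnegative for every integer $i$. By \eqref{hecke} on $\mathrm{Bl}$,
\[
\chi(\cG_{i+1})-\chi(\cG_i)=c_1(K_i)+r_i\bigl(p(i+1)-p(i)\bigr).
\]
Since $\chi(\cG_{i_0})=Np(i_0)$, summation by parts gives
\[
\chi(\cG)\ge\sum_{i\le i_0}(r_i-r_{i-1})\,p(i)\ge0 .
\]

\emph{Step 2: a minimal lattice.} For a torsion-free sheaf $E$ of rank $\rho$ on $Y$, put
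\[
\beta(E)=\frac{c_1(E)}{\rho}-\frac{K_Y}{2},\qquad \nu(E)=\frac{\beta(E)\cdot H}{H^2},\qquad \Delta(E)=2\rho c_2(E)-(\rho-1)c_1(E)^2 .
\]
Riemann--Roch gives
\begin{equation}\label{RR}
\chi(E)=\rho\Bigl(\frac{\beta(E)^2}{2}-\frac{\sigma(Y)}{8}\Bigr)-\frac{\Delta(E)}{2\rho},\qquad
\chi(E(H))-\chi(E)=\rho H^2\Bigl(\nu(E)+\frac12\Bigr).
\end{equation}
There are lattices with torsion-free restriction to $Y$, for instance the reflexive ones. By Step~1 we can choose one of them, $\cF$, with $\chi(\cF)$ minimal.

If $E''$ in \eqref{hecke} is torsion-free, then $\cF'$ and $\cF'(Y)$ also have torsion-free restriction. Comparing $\cF$ with these two lattices gives $\nu(E'')\ge-1/2$ and $\nu(E')\le1/2$, whenever these sheaves are nonzero. So every Harder--Narasimhan factor $E$ of $\cF|_Y$ has $|\nu(E)|\le1/2$. Bogomolov's inequality $\Delta(E)\ge0$ \cite[Thm.~3.4.1]{HL} and the Hodge index theorem now give
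\[
\chi(E)\le\rk E\cdot\frac{4\nu(E)^2H^2-\sigma(Y)}{8}\le\rk E\cdot\frac{H^2-\sigma(Y)}{8}.
\]

\emph{Step 3: equality.} Here $\sigma(Y)=H^2$ and $\chi(\cF)\ge0$. So $\chi(\cF)=0$, and every factor has $\nu=\pm1/2$. If there is a factor with $\nu=-1/2$, apply \eqref{hecke} with that factor as $E''$. In either case we obtain a lattice $\cV$ such that $V=\cV|_Y$ is semistable, $\nu(V)=1/2$ and $\chi(V)=0$.

By \eqref{RR}, $\Delta(V)=0$. Bogomolov's inequality for the double dual of $V$ then shows that $V$ is locally free. Hence so is $\cV$.

The bundle $\sEnd\,V$ is semistable \cite[Thm.~3.1.4]{HL}, with $c_1=0$ and $c_2=\Delta(V)=0$. Such a bundle is an iterated extension of stable bundles with numerically trivial Chern classes \cite[Thm.~2]{Simpson}. These stable bundles are unitary flat by Donaldson's theorem \cite{Donaldson}.
\end{proof}

\subsection{An extremal ball quotient}
Let $F$ be the Fermat quintic $a_0^5+a_1^5+a_2^5=0$, and let $Z_i\subset F$ be the five points where $a_i=0$. Use coordinates $a$ and $b$ on the two factors of $F\times F$. Let $B$ be the blow-up of the $75$ points of $\bigcup_iZ_i\times Z_i$. Denote its exceptional divisor by $E=E_0+E_1+E_2$.

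The form $\delta=a_0^5b_2^5-a_2^5b_0^5$ agrees on $F\times F$, up to sign, with the other two minors of the same shape. Its zero set has ordinary fivefold points at the $75$ points and is smooth elsewhere. Its strict transform is thus a smooth divisor in $|5\mathcal M|$, where $\mathcal M=\OO(1,1)-E$. Let $Y_0\to B$ be the cyclic cover $y^5=\delta$, where $y$ is a section of $\mathcal M$.

This is Hirzebruch's surface of exponent five for the complete quadrangle \cite{Hirzebruch}. Set $L=\OO(2,2)-E$ on $Y_0$. We have
\[
K_{Y_0}=K_B+4\mathcal M=3L,\qquad L^2=5(200-75)=625,
\]
\[
\chi(\OO_{Y_0})=\sum_{i=0}^4\chi(B,-i\mathcal M)=\sum_{i=0}^4\Bigl(25(i+1)^2-75\binom i2\Bigr)=625 .
\]
The sections $a_0b_1b_2$, $a_1b_0b_2$, $a_2b_0b_1$ generate $L-\OO(1,0)$. By symmetry, $L-\OO(0,1)$ is globally generated too. So $L$ is globally generated and has positive degree on every curve, hence is ample.

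\begin{lemma}\label{ball}
The pair $(Y_0,L)$ is extremal.
\end{lemma}

\begin{proof}
It suffices to show that $H^0(2L+\lambda)=0$ for general $\lambda\in\Pic^0(Y_0)$. Indeed, the same then holds for $-\lambda$, and for $L$ in place of $2L$. By Serre duality and $\chi(L)=\chi(2L)=0$, both $L+\lambda$ and $2L+\lambda$ are acyclic. So we may take $\cU=3L+\lambda$. We compute the sections at one point of $\Pic^0$, and then use a first-order deformation as in \cite{GL}.

Let $\zeta$ be a primitive fifth root of unity. Let $\cB$ be the sheaf on $\PP^2$ with generators $e_i$, for $i\in\mathbb Z/5$, and relations
\[
(a_0+\zeta^ia_2)e_i+a_1e_{i+1}=0 .
\]
The determinant of this presentation is the equation of $F$. So $\cB$ is a line bundle of degree $10$ on $F$, the bundle $\cB(-1)$ is acyclic, and the $e_i$ are a basis of $H^0(\cB)$. Let $p_i\in Z_1$ be the point where $a_0=-\zeta^ia_2$. The relations show that $e_{i-k}$ vanishes at $p_i$ to order exactly $k$, for $0\le k\le4$.

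The sections $a_0b_2$ and $a_2b_0$ generate $\mathcal P=\OO(1,1)-E_0-E_2$ on $B$. For $k\ge0$, the kernel of the resulting surjection $\OO^{k+1}\to\mathcal P^k$ is a sum of copies of $\mathcal P^{-1}$. The bundle $(\cB\boxtimes\cB)\otimes\mathcal P^{-1}$ is acyclic. So every section of $(\cB\boxtimes\cB)\otimes\mathcal P^k$ has the form
\[
s=\sum_{i,j}f_{ij}(a_0b_2,a_2b_0)\,e_i\boxtimes e_j,
\]
with binary forms $f_{ij}$ of degree $k$. Near $(p_i,p_j)$, the ratio $a_0b_2/a_2b_0$ equals $\zeta^{i-j}$ up to terms of order five. Hence, up to nonzero constants, the coefficients of $1$, $a_1$ and $b_1$ in the expansion of $s$ at this point are
\begin{equation}\label{jets}
f_{ij}(\zeta^{i-j},1),\qquad f_{i-1,j}(\zeta^{i-j},1),\qquad f_{i,j-1}(\zeta^{i-j},1).
\end{equation}

Consider $\mathcal L=(\cB\boxtimes\cB)\otimes\mathcal M^2$ on $Y_0$. It lies in $2L+\Pic^0(Y_0)$. A section of $\mathcal L$ is a sum $\sum_{i=0}^4y^is_i$, where $s_i$ is a section of $(\cB\boxtimes\cB)\otimes\mathcal M^{2-i}$ on $B$. We have $s_3=s_4=0$, since $H^0(\cB(-1))=0$. For $s_0$ we have $k=2$, and all the coefficients \eqref{jets} vanish. Each $f_{ij}$ then has three distinct zeros, so $s_0=0$. Thus every section is of the form $ys_1+y^2s_2$.

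The maps
\[
\phi_0=(a_0b_2:a_2b_0:y),\qquad \phi_1=(a_1b_2:a_2b_1:y)
\]
are morphisms from $Y_0$ onto smooth plane quintics. For $i=0,1$, the curve $\Sigma\subset Y_0$ over a point of $Z_i\times Z_i$ is a plane quintic with coordinates $(a_i:b_i:y)$. It is mapped isomorphically by $\phi_i$ and contracted by $\phi_{1-i}$. We have $\mathcal L|_\Sigma\cong\OO_\Sigma(2)=\omega_\Sigma$. The section $ys_1+y^2s_2$ restricts to the quadratic form
\[
y\cdot(\text{linear part of }s_1)+y^2\cdot(\text{value of }s_2).
\]
On a plane quintic, $H^1(\OO)$ is dual to the space of quadratic forms. On the target of $\phi_0$, let $\xi_0$ extract the coefficient of $y^2$. On the target of $\phi_1$, let $\xi_1$ extract the coefficient of $y\cdot a_1b_2$. Put $\xi=\phi_0^*\xi_0+\phi_1^*\xi_1\in H^1(\OO_{Y_0})$.

Suppose that $\xi\cup(ys_1+y^2s_2)=0$ in $H^1(\mathcal L)$. Restricting to the curves over $Z_0\times Z_0$ shows that $s_2$ vanishes on $Z_0\times Z_0$. So $s_2=0$, because $H^0(\cB)\to H^0(\cB|_{Z_0})$ is bijective. Restricting to the curves over $Z_1\times Z_1$ shows that the second coefficient in \eqref{jets} vanishes for $s_1$. The first vanishes because $\mathcal M=\mathcal P-E_1$. Each of the linear forms $f_{ij}$ then has two distinct zeros, so $s_1=0$.

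Hence no nonzero section of $\mathcal L$ deforms to first order in the direction $\xi$. Take a smooth curve in $\Pic(Y_0)$ through $\mathcal L$ with this tangent direction. If the line bundle at its generic point had a nonzero section, rescaling by a power of a local parameter would give a nonzero section of $\mathcal L$ that does deform. So it has none, and the lemma follows by semicontinuity.
\end{proof}

\subsection{Base change and blowing up}

\begin{proof}[Proof of Proposition~\ref{supply}]
Map $Y_0$ to $\PP^1\times\PP^1$ by $(a_0:a_2)$ and $(b_0:b_2)$. Let $P_0$ be the blow-up of $\PP^1\times\PP^1$ at the $27$ images of the points of $\bigcup Z_i\times Z_i$. Write its exceptional divisor as $E'=E_0'+E_1'+E_2'$. The map lifts to a finite map $Y_0\to P_0$, under which $E_0',E_1',E_2'$ pull back to $E_0,5E_1,E_2$. So $5L$ is the pullback of
\[
\Lambda_0=\OO(10,10)-5E_0'-E_1'-5E_2',
\]
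which is therefore ample. Fix a multiple $\kappa$ of $10$ such that $(\kappa/5)\Lambda_0-E'-\OO(1,1)$ is nef.

Let $\psi\colon\PP^1\times\PP^1\to\PP^1\times\PP^1$ be a product of two maps of degree $n$. Compose it first with a general automorphism of the target, and then with a general automorphism of the source. Let $Y_1\to P_1$ be the base change of $Y_0\to P_0$ by $\psi$. From now on $\OO(i,j)$, the set $Z$ and the given curves refer to the source of $\psi$. By Kleiman's transversality theorem \cite[Thm.~III.10.8]{Hartshorne}, the following hold.
\begin{itemize}
\item $Y_1$ is smooth, and $P_1$ is the blow-up of $27n^2$ distinct points, which avoid $Z$ and the curves.
\item The preimage in $Y_1$ of each given curve is smooth.
\item $Y_1\to\PP^1\times\PP^1$ is \'etale over $Z$.
\item The image of $\{y=0\}$ avoids the product of the two projections of $Z$.
\end{itemize}
The surface $Y_1$ is connected, since $\psi_*\OO=(\OO\oplus\OO(-1)^{n-1})^{\boxtimes2}$.

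Let $P$ be the blow-up of $P_1$ in $Z$, and let $Y$ be the blow-up of $Y_1$ in the preimage of $Z$. Then $Y\to P$ is finite. Set
\[
H=L-E_Z,\qquad \Lambda=(\kappa/5)\Lambda_0-\kappa E_Z .
\]
Assertion (1) is clear.

We check that $(Y,H)$ is extremal. Let $\mathcal I_Z$ be the ideal of $Z$. On $Y_1$ we have $L=\OO(n,n)+\mathcal M$, and $\mathcal I_Z(n,n)$ is globally generated. Multiplying by $y$ shows that $\mathcal I_ZL$ is globally generated away from $\{y=0\}$.

Next choose forms of bidegrees $(n,0)$ and $(0,n)$ whose zero sets are given by the two projections of $Z$. They have no common zero on $\{y=0\}$. Multiplying them by sections of the globally generated bundles $L-\OO(n,0)$ and $L-\OO(0,n)$ shows that $\mathcal I_ZL$ is globally generated along $\{y=0\}$ as well. Thus $H$ is globally generated.

The class $2L-\OO(n,n)$ is nef. So is $\OO(1,1)-E_p$ for every $p\in Z$, where $E_p$ is the exceptional divisor over $p$. Since $n>2|Z|$, it follows that $2H-\OO(1,1)$ is nef. Also $H$ has positive degree on every curve contracted by $Y\to\PP^1\times\PP^1$. Hence $H$ is ample, and so is $\Lambda$.

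Let $\cU_0$ be the line bundle given by Lemma~\ref{ball}, and put
\[
\cU=\cU_0+\OO(n-1,n-1)-E_Z .
\]
Since $K_Y=K_{Y_0}+\OO(2n-2,2n-2)+E_Z$, we have $2\,\cU\equiv K_Y+3H$. The bundle $\psi_*\OO(n-1,n-1)$ is trivial. Both $\OO_Y$ and $\OO_Y(E_Z)$ have derived direct image $\OO_{Y_1}$. So for $i=1,2$ the cohomology of $\cU-iH$ is a sum of copies of that of $\cU_0-iL$, and it vanishes. Thus $(Y,H)$ is extremal.

For (2), suppose that $C$ has $\ell'$ components, of which $\mu_p\le2$ come from curves through $p\in Z$. Then
\[
\Lambda-C-K_P=\Bigl[\frac\kappa5\Lambda_0-E'-\OO(n,n)\Bigr]+(n+2-\ell')\,\OO(1,1)-\sum_{p\in Z}(\kappa+1-\mu_p)E_p .
\]
The bracket is nef by the choice of $\kappa$. The remainder is nef and big, because $n>\ell+(\kappa+1)|Z|$. So (2) follows from Kawamata--Viehweg vanishing.

For (3), the curve $C_Y$ is isomorphic to its smooth image in $Y_1$. It suffices to show that $H^i(Y,\cA(-C_Y))=0$ for $i=0,1$; the case $\cA=\OO$ then gives connectedness. We may assume that $\cA$ is unitary flat, and hence pulled back from $Y_1$. The bundle $\OO(-C_Y)$ is $\OO(-1,-1)$ twisted by a reduced sum of exceptional curves of $Y\to Y_1$. Therefore
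\[
H^i(Y,\cA(-C_Y))=H^i(Y_1,\cA\otimes\OO(-1,-1)).
\]
The bundle $\cA^\vee\otimes\OO(1,1)$ on $Y_1$ is Nakano semipositive, and it is Nakano positive on a dense open set. By the Grauert--Riemenschneider theorem \cite{GR}, its twist by $K_{Y_1}$ has no higher cohomology. Serre duality gives the required vanishing.
\end{proof}

\end{document}
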